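\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BP}{\mathbb P}
\newcommand{\BE}{\mathbb E}
\newcommand{\bfk}{\mathbf k}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

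\title[Multiplicity and the dimension of Quot schemes]{Multiplicity and the dimension of Quot schemes\\ and moduli spaces of sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a coherent sheaf of dimension $m\geq 3$ on a projective scheme in characteristic $0$, and let $e$ be its largest Hilbert--Samuel multiplicity. We prove that, if $P$ is the Hilbert polynomial of a lower dimensional quotient of $F$, then the dimension of $\Quot(F,P+n)$ is asymptotic to $\frac{m^2}{4}(e/m!)^{2/m}n^{2-2/m}$ as $n\to\infty$. We obtain the analogous formula for moduli spaces of semistable sheaves on normal varieties, and for framed sheaves on $\BP^m$. The proof goes by degenerating finite modules to modules on a union of two planes.
\end{abstract}

\maketitle
\tableofcontents

\subsection*{Key words} Quot schemes, moduli of sheaves, framed sheaves, Hilbert--Samuel multiplicity, commuting matrices.

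\subsection*{2020 MSC} 14C05, 14D20, 13H15.

\section{Introduction}

This paper computes the asymptotic dimension of two classical moduli spaces: \emph{Grothendieck's Quot scheme} and the \emph{moduli space of semistable sheaves}. The ground field $\bfk$ is algebraically closed of characteristic $0$. Let $X$ be a polarised projective scheme, and let $F$ be a coherent sheaf on $X$ with support of dimension $m$. The \emph{multiplicity} of $F$ at a closed point $p$ is the integer
\[
e_p(F)=\lim_{j\to\infty}\frac{m!}{j^m}\dim_{\bfk}F_p/\mm_p^jF_p,
\]
and we set $e(F)=\max_pe_p(F)$. We also set
\[
\gamma_m(e)=\frac{m^2}{4}\Bigl(\frac{e}{m!}\Bigr)^{2/m}.
\]

Our main result, proved in Section \ref{sec:global}, puts no condition on the singularities of $X$ or of $F$.

\begin{thm}\label{thmA}
Let $F$ be a coherent sheaf of dimension $m\geq3$ on a projective scheme $X$. Let $P$ be a polynomial of degree less than $m$, possibly zero, such that $\Quot_X(F,P)\neq\emptyset$. Then
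\[
\lim_{n\to\infty}\frac{\dim\Quot_X(F,P+n)}{n^{2-2/m}}=\gamma_m(e(F)).
\]
\end{thm}

The upper bound is uniform when $F$ moves in a bounded family. This allows us to treat the moduli space $\mathrm M_X(P)$ of Gieseker semistable sheaves with Hilbert polynomial $P$.

\begin{thm}\label{thmB}
Let $X$ be a normal projective variety of dimension $m\geq3$, and let $P$ be the Hilbert polynomial of a slope stable torsion free sheaf of rank $r$ on $X$. Then
\[
\lim_{n\to\infty}\frac{\dim \mathrm M_X(P-n)}{n^{2-2/m}}=\gamma_m\bigl(r\cdot e(\OO_X)\bigr).
\]
\end{thm}

Our starting point was the moduli space $\Fr_{r,n}(\BP^m)$ of torsion free sheaves on $\BP^m$ with Chern character $(r,0,\ldots,0,-n)$, framed along a hyperplane. Cazzaniga and Ricolfi \cite{CR} identified it with $\Quot_{\BA^m}(\OO^{\oplus r},n)$ for $m\geq3$. For $m=3$, the case underlying higher rank Donaldson--Thomas theory, our method gives explicit bounds in every rank.

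\begin{thm}\label{thmC}
For integers $r\geq1$ and $n\geq0$ set
\[
\Psi_r(n)=\max_{\kappa\in\mathbb Z,\ \kappa\geq2}\Bigl(\frac{r\kappa}{2}\,n-\frac{r^2\kappa^2(\kappa^2-4)}{48}\Bigr).
\]
Then
\[
\Psi_r(n)-1\;\leq\;\dim\Fr_{r,n}(\BP^3)\;\leq\;\Psi_r(n)+\frac{3r+5}{2}\,n .
\]
In particular, for $n\geq r$ the dimension is $\frac1{16}r^{2/3}(6n)^{4/3}+O(rn)$, with an absolute implied constant.
\end{thm}

These theorems determine leading terms. We do not compute the dimensions exactly.

\smallbreak
Earlier work on the growth of these dimensions concerns mostly the Hilbert scheme of points of a smooth variety. Iarrobino \cite{Iar72} found Grassmannians of dimension of order $n^{2-2/m}$ inside $\Hilb^n\BA^m$, and the lower bounds in Theorems \ref{thmA} and \ref{thmB} are his construction. Brian\c{c}on and Iarrobino \cite{BI} proved an upper bound of the same order. Improving it for $m=3$ is a problem of Sturmfels \cite[Problem 2.4.c]{Stu}. Ramkumar and Sammartano \cite{RS} obtained $\dim\Hilb^n\BA^3\leq3.64\,n^{4/3}$ for large $n$, whereas $\gamma_3(1)=0.681\ldots$ Their bound is one on tangent spaces, and Mackenzie and Rezaee \cite{MR} have since shown that powers of the maximal ideal have the largest tangent space among ideals of their colength in three variables. Such estimates cannot give the true constant, because the tangent space at a power of the maximal ideal has dimension asymptotic to $4\gamma_m(1)n^{2-2/m}$. We refer to \cite{Poo} for the regime in which $m$ is comparable to $n$, to \cite{GL} for large families on singular surfaces, and to \cite{ABJR} for the use of Quot schemes of points in the study of moduli of sheaves on $\BP^3$.

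\smallbreak
In place of tangent spaces we use the following principle (Proposition \ref{prop:cut}). If a finite $\bfk[x,y,z]$-module $M$ is killed by $xy$, then the stack of \emph{all} finite modules supported at the origin has dimension at most $\dim\End(M)$ at $M$. This follows from a theorem of Lusztig \cite{Lus} on preprojective algebras. It remains to degenerate an arbitrary quotient of $F$ to a module killed by $xy$ which has few endomorphisms. As in \cite{BI,RS} we first pass to Borel-fixed monomial modules, and as in \cite{RS} we cut these into planar slices. The new point is to share the slices evenly between two planes. For $m=3$ we cut along a diagonal, and for $m\geq4$ we cut at random.

\section{Finite modules and commuting matrices}

In this section we attach a local dimension to every finite module, and we bound it for modules on a union of two planes.

\subsection{Local dimension and degenerations}
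Let $S=\bfk[x_1,\ldots,x_m]$ and $\mm=(x_1,\ldots,x_m)$. For $m\geq 3$, the last three variables are also called $x,y,z$, in this order. A \emph{finite module} is an $S$-module of finite length supported at the origin. Its \emph{Hilbert function} is $j\mapsto\dim\mm^jM/\mm^{j+1}M$.

Let $C_m(n)$ be the variety of commuting $m$-tuples of nilpotent $n\times n$ matrices. A finite module $M$ of length $n$, with a basis, is a point of $C_m(n)$, and we set
\[
\delta_m(M)=\dim_MC_m(n)-n^2 .
\]
The locus $\mathrm Q_{m,r}(n)\subset\Quot_{\BA^m}(\OO^{\oplus r},n)$ of quotients supported at the origin is the quotient of an open subset of $C_m(n)\times(\bfk^n)^r$ by a free action of $\GL_n$, see \cite{CR}. Hence
\begin{equation}\label{eq:quot}
\dim_{[S^{\oplus r}\twoheadrightarrow M]}\mathrm Q_{m,r}(n)=rn+\delta_m(M).
\end{equation}

The group $\GL_n\times\GL_m$ acts on $C_m(n)$ by conjugation and by linear changes of variables. We say that $M$ \emph{degenerates} to $M_0$ if $M_0$ lies in the closure of the orbit of $M$. For instance, $M$ degenerates to the associated graded module of any filtration by submodules.

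\begin{lemma}\label{lem:delta}
Let $M$ be a finite module of length $n$.
\begin{enumerate}
\item If $M$ degenerates to $M_0$, then $\delta_m(M)\leq\delta_m(M_0)$.
\item If $M$ has $g$ generators over $\bfk[x,y,z]$, then $\delta_m(M)\leq\delta_3(M)+(m-3)gn$, where on the right $M$ is viewed as a $\bfk[x,y,z]$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
The group is connected, so every irreducible component through $M$ contains $M_0$. This proves (1). The fibre of the projection $C_m(n)\to C_3(n)$ through $M$ lies in $\End_{\bfk[x,y,z]}(M)^{m-3}$, and this proves (2).
\end{proof}

\begin{definition}
A \emph{stable set} of rank $r$ is a finite set $\pi$ of monomials of $S^{\oplus r}=\bigoplus_iS\epsilon_i$ which is closed under dividing by a variable, and under replacing a factor $x_i$ by $x_j$ with $j>i$. We write $M(\pi)$ for the monomial quotient of $S^{\oplus r}$ with basis $\pi$. We allow some $\epsilon_i$ not to belong to $\pi$.
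\end{definition}

\begin{lemma}\label{lem:gin}
A finite module with $r$ generators degenerates to a module $M(\pi)$ with the same Hilbert function, where $\pi$ is a stable set of rank $r$.
\end{lemma}

\begin{proof}
Rescaling the variables, the module degenerates to $\bigoplus_j\mm^jM/\mm^{j+1}M$. Filtering by the submodules spanned by the first $i$ generators, we reach a module $\bigoplus_{i=1}^rS/I_i$ with each $I_i$ homogeneous. Now make a general change of variables and take initial ideals. Generic initial ideals are Borel-fixed, and in characteristic $0$ the monomials outside such an ideal form a stable set \cite[Sec.~15.9]{Eis}.
\end{proof}

\subsection{Modules on two planes}
Fix $q\geq3$, and grade $B=\bfk[u,v]$ by $\mathbb Z/q$, with $\deg u=1$ and $\deg v=-1$. Graded $B$-modules are the representations of the preprojective algebra of the cyclic quiver with $q$ vertices. We need the following case of a theorem of Lusztig.

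\begin{theorem}[{\cite[Thm.~12.3]{Lus}}]\label{thm:lusztig}
Let $\mathbf d=(d_i)_{i\in\mathbb Z/q}$. The variety $\Lambda_{\mathbf d}$ of graded $B$-module structures on $\bigoplus_i\bfk^{d_i}$ for which $u$ and $v$ are nilpotent has pure dimension $\sum_id_id_{i+1}$.
\end{theorem}

The passage from modules on a Kleinian singularity to such representations, used in the next proof, is standard in the McKay correspondence; see for instance \cite{CGGS}.

\begin{corollary}\label{cor:planes}
The locus $\{(X,Y,Z)\in C_3(n)\mid XY=0\}$ has dimension at most $n^2$.
\end{corollary}

\begin{proof}
Take $q\geq n$. Setting $x=u^q$, $y=v^q$ and $z=uv$, the degree $0$ part of $B$ is $B_0=\bfk[x,y,z]/(xy-z^q)$. A finite module $M$ of length $n$ killed by $xy$ is also killed by $z^q$, so it is a $B_0$-module. It is the degree $0$ part of $B\otimes_{B_0}M$. The latter module is nilpotent and generated in degree $0$, and its dimension vector has $d_0=n$ and $d_i\leq2n$.

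Our locus is therefore covered by the images of finitely many maps $\Lambda_{\mathbf d}^\circ\to C_3(n)$, where $\Lambda_{\mathbf d}^\circ\subset\Lambda_{\mathbf d}$ is the open set of modules generated in degree $0$. The group $\prod_{i\neq0}\GL_{d_i}$ acts freely on the fibres. So each image has dimension at most $\sum_id_id_{i+1}-\sum_{i\neq0}d_i^2\leq d_0^2$.
\end{proof}

\begin{prop}\label{prop:cut}
If $M$ is a finite $\bfk[x,y,z]$-module killed by $xy$, then $\delta_3(M)\leq\dim\End(M)$.
\end{prop}

\begin{proof}
Choose a linear projection $\rho$ from the space of $n\times n$ matrices onto its subspace $\End(M)$. The linear map
\[
T\longmapsto\bigl(\rho(T),[T,X],[T,Y],[T,Z]\bigr)
\]
is injective when $(X,Y,Z)$ is the point $M$, hence for all $(X,Y,Z)$ in an open neighbourhood of $M$ in $C_3(n)$. Since $XY$ commutes with $X$, $Y$ and $Z$, on this neighbourhood the equation $XY=0$ is equivalent to $\rho(XY)=0$. The latter consists of $\dim\End(M)$ scalar equations, and $M$ satisfies them. We conclude by Krull's principal ideal theorem and Corollary \ref{cor:planes}.
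\end{proof}

\section{Degenerating monomial modules}

In this section we degenerate the modules $M(\pi)$ to modules on two planes and count endomorphisms. The outcome is the local form of our upper bound, Theorem \ref{thm:local}. We write $a_+=\max(a,0)$.

\subsection{Three variables}
We begin with a count in two variables.

\begin{lemma}\label{lem:count}
Let $\lambda$ be a stable set of rank $1$ in the variables $x,z$, containing $(xz)^U$. Let $B_t$ be the set of monomials $v$ for which there is a monomial $p$ with $p(xz)^t\notin\lambda$ and $pv\in\lambda$. Then
\[
\sum_{t=1}^U|B_t|\geq\sum_{t=1}^Ut(2t+1).
\]
\end{lemma}

\begin{proof}
Replacing $\lambda$ by the stable set $\{v\mid v(xz)^j\in\lambda\}$ can only shrink the sets $B_t$. We may thus assume $(xz)^{U+1}\notin\lambda$.

Let $H_i$ be the number of monomials of degree $i$ in $\lambda$, and put $A_i=i+1-H_i$. A monomial of degree $i$ lies in $\lambda$ exactly when its $x$-exponent is less than $H_i$. It lies outside $\lambda$ exactly when its $z$-exponent is less than $A_i$. For $1\leq t\leq U$, let $D_t$ be the least degree of a monomial $x^tz^c\notin\lambda$, and let $d_t$ be the least degree of a monomial $x^az^t\notin\lambda$. Stability gives
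\[
D_t\geq2U+1,\qquad 2t<d_t\leq2U+2 .
\]

There are $t(2t+1)$ monomials of degree less than $2t$. Taking $p=z^{D_t-2t}$ and sorting by the degree $i$ of $pv$, we see that at most $\sum_{i<D_t}(A_i-D_t+2t)_+$ of them are missing from $B_t$. Taking $p=x^{d_t-2t}$, we see that $B_t$ contains at least $\sum_{i\geq d_t}(H_i-d_t+2t)_+$ monomials of degree at least $2t$. So it is enough to prove, for each $i$, that
\begin{equation}\label{eq:level}
\sum_{t\,:\,D_t>i}(A_i-D_t+2t)_+\;\leq\sum_{t\,:\,d_t\leq i}(H_i-d_t+2t)_+ .
\end{equation}
Put $\tau(a)=\sum_{j\geq0}(a-2j)_+$, and note that $t<A_i$ implies $d_t\leq i$. There are two cases.

\begin{enumerate}
\item Suppose $A_i\leq U+1$. Since $D_t\geq2U+1$, the left side of \eqref{eq:level} is at most $\tau(A_i-1)$. On the right, each $t$ with $1\leq t<A_i$ contributes at least $(H_i-i+2t)_+=(2t+1-A_i)_+$. These numbers add up to $\tau(A_i-1)$.

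\item Suppose $A_i\geq U+2$. Then $H_i\leq U+1$, for otherwise $\lambda$ would contain a multiple of $(xz)^{U+1}$ of degree $i$. On the left, $D_t>i$ forces $t<H_i$, and the corresponding term is at most $(2t-H_i)_+$. So the left side is at most $\tau(H_i-2)$. On the right, every $t\leq U$ occurs and contributes at least $(H_i-2-2(U-t))_+$. These numbers add up to $\tau(H_i-2)$.
\end{enumerate}
This proves \eqref{eq:level}.
\end{proof}

For an integer $G\geq0$, set
\[
\beta_r(G)=\sum_{i=0}^{r-1}\ \sum_{0\leq h<G-i}\binom{2\lfloor h/r\rfloor+2}{3}.
\]

\begin{prop}\label{prop:three}
Let $\pi$ be a stable set of rank $r$ in $x,y,z$, of cardinality $n$. By passing repeatedly to associated graded modules of filtrations by submodules, $M(\pi)$ degenerates to a module $M_0$ which is killed by $xy$ and satisfies
\[
\dim\End(M_0)\leq Gn-\beta_r(G),
\]
where $G$ is the number of generators of $M_0$.
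\end{prop}

\begin{proof}
Let $R=\bfk[x,y,z]/(xy)$. The graded module of the $xy$-adic filtration of $M(\pi)$ is a direct sum of monomial quotients of $R$, one for each monomial $(xy)^j\epsilon_i\in\pi$. Let $G$ be their number. Using the exact sequences
\[
0\to R/(J\cap J')\to R/J\oplus R/J'\to R/(J+J')\to0
\]
repeatedly, we degenerate further to
\[
M_0=\bigoplus_{h=0}^{G-1}R/J_h,\qquad J_0\subseteq J_1\subseteq\cdots\subseteq J_{G-1}.
\]
These steps do not change the number of summands in which a given monomial $u$ of $R$ is nonzero, namely
\[
f(u)=\bigl|\{(i,j)\mid u(xy)^j\epsilon_i\in\pi\}\bigr|.
\]
Hence the monomial basis of $R/J_h$ is $\lambda_h=\{u\mid f(u)>h\}$. It contains $1$, and it is closed under replacing $x$ or $y$ by $z$.

In a monomial of $\pi$ we may replace a factor $xy$ by $xz$ or by $y^2$, and at most $r$ of the pairs counted by $f(u)$ have $j=0$. Thus $f(uxz)\geq f(u)-r$ for $u\in\bfk[x,z]$, and $f(uy^2)\geq f(u)-r$ for $u\in\bfk[y,z]$. It follows that, if $h'\geq h+tr$ and $u\in\lambda_{h'}$, then
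\begin{equation}\label{eq:shadow}
u(xz)^t\in\lambda_h\ \text{ if }u\in\bfk[x,z],\qquad uy^{2t}\in\lambda_h\ \text{ if }u\in\bfk[y,z].
\end{equation}

Let $b(h,h')$ be the number of $v\in\lambda_h$ with $vJ_{h'}\not\subseteq J_h$. Then $\Hom(R/J_{h'},R/J_h)$ has dimension $|\lambda_h|-b(h,h')$, so that
\[
\dim\End(M_0)=Gn-\sum_{h,h'}b(h,h').
\]
Fix $0\leq i<r$ and $0\leq h<G-i$. Put $U=\lfloor(G-1-i-h)/r\rfloor$, and $h_t=h+i+tr$ for $1\leq t\leq U$. We exhibit two disjoint sets of monomials counted by $b(h,h_t)$.

\begin{enumerate}
\item By \eqref{eq:shadow}, the stable set $\lambda=\lambda_h\cap\bfk[x,z]$ contains $(xz)^U$, and $p(xz)^t\notin\lambda$ implies $p\in J_{h_t}$. So all elements of the set $B_t$ of Lemma \ref{lem:count} are counted.

\item Let $y^a$ be the least power of $y$ in $J_h$. By \eqref{eq:shadow} we have $a>2t$ and $y^{a-2t}\in J_{h_t}$. All monomials in $y,z$ of degree less than $a$ lie in $\lambda_h$. So all monomials in $y,z$ of degree less than $2t$ are counted, and $t(2t-1)$ of them are divisible by $y$.
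\end{enumerate}
By Lemma \ref{lem:count},
\[
\sum_{t=1}^Ub(h,h_t)\geq\sum_{t=1}^U4t^2=\binom{2U+2}{3}.
\]
Summing over $i$ and $h$ gives $\sum_{h,h'} b(h,h')\geq\beta_r(G)$.
\end{proof}

\begin{lemma}\label{lem:psi}
For all $G,n\geq0$ we have $Gn-\beta_r(G)\leq\Psi_r(n)+(r-1)n/2$. Moreover, for $n\geq r$,
\[
\Psi_r(n)=\gamma_3(r)\,n^{4/3}+O(r^{4/3}n^{2/3})
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
Since $Gn-(r-1)n/2=\sum_{i=0}^{r-1}(G-i)n/r$, we have
\[
Gn-\beta_r(G)-\frac{r-1}{2}\,n\leq\sum_{i=0}^{r-1}\ \sum_{0\leq h<G-i}\Bigl(\frac nr-\binom{2\lfloor h/r\rfloor+2}{3}\Bigr)\leq r\sum_{j\geq0}\Bigl(n-r\binom{2j+2}{3}\Bigr)_+ .
\]
Now $\sum_{j<p}\binom{2j+2}{3}=p^2(p^2-1)/3$. So the right side equals the expression maximised in the definition of $\Psi_r(n)$, evaluated at $\kappa=2p$ for some $p\geq1$. For the second claim write $n=rk^3/6$. The expression becomes $r^2(\kappa k^3/12-\kappa^4/48+\kappa^2/12)$, and its maximum over the integers $\kappa\geq2$ is $r^2(k^4/16+O(k^2))$.
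\end{proof}

\subsection{Two isoperimetric inequalities}
For a given rank $r$ and an integer $p\geq1$, define a concave nondecreasing function $\sigma_p$ on $[0,\infty)$ by
\[
\sigma_p\Bigl(r\frac{k^p}{p!}\Bigr)=r\frac{k^{p-1}}{(p-1)!}.
\]
Thus $\sigma_1=r$. Direct computation gives
\begin{equation}\label{eq:sigma}
\sigma_p\,\sigma_p'=\sigma_{p-1}\circ\sigma_p\quad(p\geq 2),\qquad \tfrac14\,\sigma_m(n)^2=\gamma_m(r)\,n^{2-2/m}.
\end{equation}
The first part of the next lemma is a crude form of the classical estimates of Macaulay and Green \cite{Gre}.

\begin{lemma}\label{lem:iso}
Let $\Lambda$ be a stable set of rank $r$ in $p$ variables.
\begin{enumerate}
\item At most $\sigma_p(|\Lambda|)$ elements of $\Lambda$ are not divisible by the last variable.
\item Let $p\geq2$ and call the last two variables $x,y$. Write the elements of $\Lambda$ as $\mu x^ay^b$, with $\mu$ free of $x$ and $y$, and set $w(\Lambda)=\sum_{\mu x^ay^b\in\Lambda}1/(a+b+1)$. Then $w(\Lambda)\leq\sigma_p(|\Lambda|)$.
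\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) by induction, the case $p=1$ being clear. Let $\Lambda_c$ be the stable set of monomials $u$ free of $x_p$ such that $ux_p^c\in\Lambda$, and put $N_c=|\Lambda_c|$. If $u\in\Lambda_c$ is divisible by $x_{p-1}$, then $u/x_{p-1}\in\Lambda_{c+1}$. By induction, $N_c-N_{c+1}\leq\sigma_{p-1}(N_c)$. The inverse function $\psi$ of $\sigma_p$ is convex, and $\psi'(N)\sigma_{p-1}(N)=N$ by \eqref{eq:sigma}. Therefore $\psi(N_c)-\psi(N_{c+1})\leq N_c$. Summing over $c$ gives $\psi(N_0)\leq|\Lambda|$, as required.

For (2), choose $\theta\in[0,1)$ uniformly at random. Let $u_s$ be the monomial of degree $s$ in $x,y$ with $x$-exponent $\lfloor\theta(s+1)\rfloor$. It is uniformly distributed among the monomials of degree $s$, and it divides $u_{s+1}$. The latter property shows that
\[
\Lambda^\theta=\{\mu x^ay^b\mid\mu u_{a+b}\in\Lambda\}
\]
is a stable set. Its expected cardinality is $|\Lambda|$, and the expected number of its elements not divisible by $y$ is $w(\Lambda)$. Now apply (1) and Jensen's inequality.
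\end{proof}

\subsection{Any number of variables}
To deal with singular sheaves, we must allow extra summands supported on a thickened hyperplane.

\begin{definition}
Fix integers $g\geq e\geq1$ and $d\geq1$. A stable set $\pi$ of rank $g$ has \emph{type} $(e,g,d)$ if $x_1^d\epsilon_i\notin\pi$ for all $i>e$. We then write $\pi=\pi'\sqcup\pi''$, where $\pi'$ is the part in the first $e$ summands.
\end{definition}

\begin{prop}\label{prop:general}
Fix $m\geq3$ and $(e,g,d)$. Let $\pi$ be a stable set of type $(e,g,d)$ in $m$ variables, of cardinality $n$. Then, uniformly in $\pi$,
\[
\delta_3(M(\pi))\leq(\gamma_m(e)+o(1))\,n^{2-2/m}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:delta} and Proposition \ref{prop:cut}, it is enough to degenerate the $\bfk[x,y,z]$-module $M(\pi)$ to a module $M_0$ killed by $xy$ for which $\dim\End(M_0)$ satisfies the stated bound.

Suppose $m=3$. Let $M_0'$ be the degeneration of $M(\pi')$ given by Proposition \ref{prop:three}, with $G$ generators. Let $M_0''$ be the graded module of the $xy$-adic filtration of $M(\pi'')$, which has at most $gd$ generators. For $M_0=M_0'\oplus M_0''$ we get
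\[
\dim\End(M_0)\leq\bigl(G|\pi'|-\beta_e(G)\bigr)+G|\pi''|+gdn=Gn-\beta_e(G)+gdn,
\]
and we conclude by Lemma \ref{lem:psi}. From now on $m\geq4$.

\smallbreak\noindent
\emph{Step 1: the degeneration.} Write the elements of $\pi$ as $\mu x^ay^bz^c$, with $\mu$ free of $x,y,z$. For each $\mu$ choose an irrational number $\theta_\mu\in(0,1)$, and give $\mu x^ay^bz^c$ the weight
\[
\min\bigl\{(a+1)\theta_\mu,\ (b+1)(1-\theta_\mu)\bigr\}.
\]
Call the monomial \emph{horizontal} if $\theta_\mu>(b+1)/(a+b+2)$, and \emph{vertical} otherwise. Multiplication by $z$ preserves the weight. On horizontal monomials $x$ preserves the weight and $y$ increases it, and on vertical monomials the roles are reversed. So the weight defines a filtration by $\bfk[x,y,z]$-submodules, with graded module
\[
M_0=M^x\oplus M^y .
\]
Here $M^x$ is spanned by the horizontal monomials and killed by $y$, while $M^y$ is spanned by the vertical ones and killed by $x$. The module $M^x$ is generated by the horizontal monomials $\mu x^ay^b\in\pi$ for which $a=0$ or $\mu x^{a-1}y^b$ is vertical. The generators of $M^y$ are described symmetrically.

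\smallbreak\noindent
\emph{Step 2: counting endomorphisms.} Let $\pi_c=\{\mu x^ay^b\mid\mu x^ay^bz^c\in\pi\}$, a stable set in $m-1$ variables. These sets decrease with $c$. Put $N_c=|\pi_c|$ and $w_c=w(\pi_c)$. Let $N_c^x$ be the number of horizontal monomials in $\pi_c$, and $G_c^x$ the number of generators of $M^x$ in $\pi_c$. Define $N^y_c$ and $G^y_c$ likewise, and put $G_c=G_c^x+G_c^y$.

For a generator $u$ of $M^x$, let $c_u$ be the least exponent with $uz^{c_u}\notin\pi$. Any homomorphism sends $u$ into the kernel of $z^{c_u}$. On $M^x$ this kernel has the same dimension as the cokernel, namely $\sum_{c<c_u}N_c^x$. Summing over $u$,
\[
\dim\End(M^x)\leq\sum_cG_c^xN_c^x .
\]

A homomorphism $M^x\to M^y$ sends $u$ into the span of the vertical monomials killed by both $y$ and $z^{c_u}$. Put $L=\lceil n^{3/(2m)}\rceil$. Exactly $G_c^y$ vertical monomials with $z$-exponent $c$ are killed by $y$, so at most $LG_0^y$ of the monomials in question have $c<L$. The others lie in the kernel of $z^{c_u}$ on $z^LM^y$, which has dimension at most $\sum_{c<c_u}N_{L+c}$. Adding the symmetric estimates, we obtain
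\begin{equation}\label{eq:end}
\dim\End(M_0)\leq\sum_c\bigl(G_c^xN_c^x+G_c^yN_c^y\bigr)+LG_0^2+\sum_cG_cN_{L+c}.
\end{equation}

\smallbreak\noindent
\emph{Step 3: averaging.} Choose the $\theta_\mu$ independently and uniformly at random. With $s=a+b$, the monomial $\mu x^ay^b$ is horizontal with probability $(a+1)/(s+2)$, and it is a generator of $M^x$ with probability
\[
\frac{b+1}{s+1}-\frac{b+1}{s+2}=\frac{b+1}{(s+1)(s+2)}.
\]
For $M^y$ one exchanges $a$ and $b$. Hence $\BE G_c=w_c$, and
\[
\BE N_c^x-\BE N_c^y=\sum_{\pi_c}\frac{a-b}{s+2}\leq0,\qquad \BE G_c^x-\BE G_c^y=\sum_{\pi_c}\frac{b-a}{(s+1)(s+2)}\geq0 .
\]
The signs hold because, for fixed $\mu$ and $s$, the exponents $a$ occurring in $\pi_c$ form an initial segment of $\{0,\ldots,s\}$. It follows that
\[
\BE G_c^x\,\BE N_c^x+\BE G_c^y\,\BE N_c^y\leq\tfrac12N_cw_c .
\]

Each of our random variables is a sum of nonnegative terms indexed by $\mu$, and terms with different $\mu$ are independent. Let $N_{\mu,c}$ and $w_{\mu,c}$ be the contributions of $\mu$ to $N_c$ and $w_c$. In $G_c^xN_c^x+G_c^yN_c^y$, and also in $G_c^2$, the products of two terms with the same $\mu$ have total expectation at most $\sum_\mu N_{\mu,c}w_{\mu,c}$. The monomials of $\pi$ with a given $\mu$ form a stable set of rank $1$ in $x,y,z$, so Lemma \ref{lem:iso} gives $w_{\mu,c}\leq(6n)^{1/3}$. By \eqref{eq:end}, there is thus a choice of the $\theta_\mu$ for which
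\begin{equation}\label{eq:average}
\dim\End(M_0)\leq\frac12\sum_cN_cw_c+(6n)^{1/3}(n+LN_0)+Lw_0^2+\sum_cw_cN_{L+c}.
\end{equation}

\smallbreak\noindent
\emph{Step 4: the error terms.} Put $\alpha=(m-2)/(m-1)$. Lemma \ref{lem:iso} in rank $g$ gives
\[
w_c=O(N_c^\alpha),\qquad N_0=O(n^{1-1/m}),\qquad w_0=O(n^{1-2/m}).
\]
So the second and third terms of \eqref{eq:average} are $O(n^{4/3+1/(2m)})$ and $O(n^{2-5/(2m)})$. Since $N_{L+c}\leq N_c^{1-\alpha}(n/L)^\alpha$, the fourth is $O(n^{1+\alpha(1-3/(2m))})$. As $m\geq4$ and $1+\alpha(1-1/m)=2-2/m$, all three are $o(n^{2-2/m})$.

Write $N_c=N_c'+N_c''$ and $w_c=w_c'+w_c''$ according to $\pi=\pi'\sqcup\pi''$. We may regard $\pi''$ as a stable set of rank $gd$ in the variables $x_2,\ldots,x_m$. Lemma \ref{lem:iso} then gives $N_0''=O(n^\alpha)$ and $w_0''=O(n^{1-2/(m-1)})$. Using $N_c''\leq N_c^{1-\alpha}(N_0'')^\alpha$, we find
\[
\sum_cN_cw_c''=O(n^{2-2/(m-1)}),\qquad\sum_cN_c''w_c'=O(n^{1+\alpha^2}).
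\]
Both are $o(n^{2-2/m})$, since $\alpha^2<1-2/m$.

\smallbreak\noindent
\emph{Step 5: the main term.} We now use the functions $\sigma_p$ in rank $e$. The stable set $\{u\mid uz^c\in\pi'\}$ has cardinality $n_c=\sum_{j\geq c}N_j'$. By Lemma \ref{lem:iso} we have $w_c'\leq\sigma_{m-1}(N_c')\leq\eta(n_c)$, where $\eta=\sigma_{m-1}\circ\sigma_m$. The function $\eta$ is increasing, and by \eqref{eq:sigma} it is the derivative of $\sigma_m^2/2$. Since $n_c-n_{c+1}=N_c'\leq N_0$,
\[
\frac12\sum_cN_c'w_c'\leq\frac12\int_0^n\eta(t+N_0)\,dt\leq\frac14\,\sigma_m(n+N_0)^2=(\gamma_m(e)+o(1))\,n^{2-2/m}.
\]
Together with Step 4, this gives the required bound on \eqref{eq:average}.
\end{proof}

\begin{theorem}\label{thm:local}
Fix integers $\ell\geq m\geq3$ and $e\geq1$, and a function $H$ such that $H(j)\leq(e+o(1))j^{m-1}/(m-1)!$ as $j\to\infty$. Let $M$ be a finite module of length $n$ in $\ell$ variables, with Hilbert function at most $H$. Then, uniformly in $M$,
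\[
\delta_\ell(M)\leq(\gamma_m(e)+o(1))\,n^{2-2/m}.
\]
\end{theorem}

\begin{proof}
Name the variables $t_1,\ldots,t_{\ell-m},x_1,\ldots,x_m$. By Lemmas \ref{lem:delta} and \ref{lem:gin} we may assume $M=M(\pi)$, with $\pi$ of rank at most $H(0)$. Choose $d_0$, and then $d\geq d_0$, such that
\[
H(d_0)<\binom{d_0+m}{m},\qquad H(d)<(e+1)\binom{d-d_0+m-1}{m-1}.
\]

Consider the monomials $\nu\in\pi$ which are free of $x_1,\ldots,x_m$. They have degree less than $d_0$. Otherwise, by stability, some summand of $\pi$ would contain all monomials of degree $d_0$ in the last $m+1$ variables, against the choice of $d_0$. So their number is at most a constant $g\geq e$. Moreover, at most $e$ of them satisfy $\nu x_1^d\in\pi$, since each such $\nu$ accounts for at least $\binom{d-d_0+m-1}{m-1}$ elements of $\pi$ of degree $d$.

Taking the $\nu$ as a basis, we may therefore regard $\pi$ as a stable set of type $(e,g,d)$ in $x_1,\ldots,x_m$. Three applications of Lemma \ref{lem:iso}(1) show that $M$ has $O(n^{1-3/m})$ generators over $\bfk[x,y,z]$. The claim follows from Lemma \ref{lem:delta}(2) and Proposition \ref{prop:general}.
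\end{proof}

\section{Quot schemes and moduli of semistable sheaves}\label{sec:global}

In this section we globalise Theorem \ref{thm:local} and prove Theorems \ref{thmA} and \ref{thmB}. After replacing the polarisation by a multiple, we view all sheaves as sheaves on a projective space $\BP^\ell$. Multiplicities are taken in dimension $m$, so $e_p(F)=0$ if $\dim F_p<m$.

\subsection{Bounded families}

\begin{lemma}\label{lem:finite}
As $E$ runs through a bounded family of sheaves on $\BP^\ell$, and $p$ through the closed points, only finitely many functions $j\mapsto\dim E_p/\mm_p^{j+1}E_p$ occur.
\end{lemma}

\begin{proof}
The pairs $(E,p)$ are parametrised by a scheme of finite type. By noetherian induction, it is enough to show that the function is generically constant on any integral affine parameter scheme $T$. Let $\mathcal E$ be the family over $T$, and let $J$ be the ideal of the section given by $p$. After shrinking $T$, the module $\bigoplus_jJ^j\mathcal E/J^{j+1}\mathcal E$ is finitely generated over a polynomial ring over $\OO(T)$. By generic freeness, after shrinking again, all its graded pieces are locally free on $T$. So is $\mathcal E/J^{j+1}\mathcal E$ for every $j$, and its fibres are the spaces $E_p/\mm_p^{j+1}E_p$.
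\end{proof}

\begin{prop}\label{prop:upper}
Fix $m\geq3$, $e\geq1$ and a polynomial $P$ of degree less than $m$. Let $F$ run through a bounded family of $m$-dimensional sheaves on $\BP^\ell$ with $e(F)\leq e$. Then, uniformly in $F$,
\[
\dim\Quot(F,P+n)\leq(\gamma_m(e)+o(1))\,n^{2-2/m}.
\]
\end{prop}

\begin{proof}
Take a quotient of $F$ with Hilbert polynomial $P+n$, and divide it by its largest subsheaf of finite length. We obtain an exact sequence
\begin{equation}\label{eq:saturated}
0\to K\to F\to Q\to0,
\end{equation}
in which $Q$ has no associated closed point and has Hilbert polynomial $P+n'$ for some $n'\leq n$. The original quotient corresponds to a point of $\Quot(K,n-n')$. Thus it lifts to the relative Quot scheme of the universal kernel over $\Quot(F,P+n')$. The base has tangent space $\Hom(K,Q)$ at \eqref{eq:saturated}. Hence
\begin{equation}\label{eq:fibration}
\dim\Quot(F,P+n)\leq\max\bigl(\dim\Hom(K,Q)+\dim\Quot(K,n-n')\bigr),
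\end{equation}
the maximum being over all sequences \eqref{eq:saturated}.

The sheaves $K$ do not form a bounded family, but their hyperplane sections do. Indeed, let $D$ be a hyperplane containing no associated point of $Q$. Then \eqref{eq:saturated} stays exact on $D$, and $Q|_D$ has the fixed Hilbert polynomial $P(t)-P(t-1)$. Since the sheaves $F|_D$ are bounded, so are the sheaves $Q|_D$ and $K|_D$. Below, $C$ denotes constants depending only on $P$ and on the given family.

\smallbreak\noindent
\emph{Step 1: $n'\geq-C$ and $\dim\Hom(K,Q)=O(n)$.} Take $D$ general, and fix $\rho$ such that all sheaves $K|_D$ are $\rho$-regular. By Mumford's argument \cite[Lecture 14]{Mum}, we have $h^i(K(\rho))=0$ for $i\geq2$, and $K$ is $(\rho+h^1(K(\rho))+1)$-regular. Now
\[
0\leq h^1(K(\rho))=h^0(K(\rho))-\chi(K(\rho))\leq h^0(F(\rho))-\chi(F(\rho))+P(\rho)+n' .
\]
It follows that $n'\geq-C$, that $K(n+C)$ is globally generated, and that $h^0(Q(\rho))\leq n+C$.

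The linear forms which are zero divisors on $Q$ have codimension at least $2$ among all linear forms. Therefore $h^0(Q(t-1))<h^0(Q(t))$ whenever $h^0(Q(t))\neq0$. Indeed, in case of equality, the determinant of the multiplication map would vanish on a hypersurface in the space of linear forms. Hence $Q(-n-C)$ has no nonzero section, and $\Hom(K,Q(-2n-C))=0$.

For $j\geq0$ there are exact sequences
\[
0\to\Hom(K,Q(-j-1))\to\Hom(K,Q(-j))\to\Hom(K|_D,Q|_D(-j)).
\]
The last space embeds in $\Hom(K|_D,Q|_D)$, whose dimension is bounded. Thus $\dim\Hom(K,Q)=O(n)$.

\smallbreak\noindent
\emph{Step 2: the local Hilbert functions of $K$.} Let $p$ be a closed point, and let $D$ be a general hyperplane through $p$. It contains no associated point of $Q$. Put $\overline K=(K|_D)_p$. The exact sequence
\[
K_p/\mm_p^jK_p\to K_p/\mm_p^{j+1}K_p\to\overline K/\mm_p^{j+1}\overline K\to0
\]
gives
\[
\dim\mm_p^jK_p/\mm_p^{j+1}K_p\leq\dim\overline K/\mm_p^{j+1}\overline K .
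\]
The equation of $D$ is a superficial element for $K_p$, so the right side is $(e_p(K)+o(1))j^{m-1}/(m-1)!$, see \cite[Secs.~8.5 and 11.1]{HS}. Also $e_p(K)=e_p(F)\leq e$, because $\dim Q<m$. By Lemma \ref{lem:finite}, only finitely many functions occur on the right side. Their maximum $H$ satisfies the hypothesis of Theorem \ref{thm:local}, and it bounds the Hilbert function of every quotient of every $K_p$.

\smallbreak\noindent
\emph{Step 3: conclusion.} Fix $\varepsilon>0$. The length $k$ quotients of $K$ supported at $p$ form a closed subset of $\mathrm Q_{\ell,H(0)}(k)$. By \eqref{eq:quot} and Theorem \ref{thm:local}, its dimension is at most $(\gamma_m(e)+\varepsilon)k^{2-2/m}+C_\varepsilon k$, where $C_\varepsilon$ is independent of $K$, $p$ and $k$. A quotient of finite length is the direct sum of its parts at the points of its support, and each point moves in at most $\ell$ dimensions. Since $k\mapsto k^{2-2/m}$ is superadditive, we get
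\[
\dim\Quot(K,k)\leq(\gamma_m(e)+\varepsilon)k^{2-2/m}+(C_\varepsilon+\ell)k .
\]
We apply this with $k=n-n'\leq n+C$, and conclude by \eqref{eq:fibration} and Step 1.
\end{proof}

\subsection{The asymptotic formulas}

\begin{proof}[Proof of Theorem \ref{thmA}]
The upper bound is Proposition \ref{prop:upper}. For the lower bound we follow Iarrobino \cite{Iar72}. Put $e=e(F)$, and let $K$ be the kernel of a quotient of $F$ with Hilbert polynomial $P$. Then $\Quot(K,n)$ injects into $\Quot(F,P+n)$, and there is a point $p$ with $e_p(K)=e$.

Let $s$ be the largest integer with $\dim K_p/\mm_p^{s+1}K_p\leq n$, and let $N$ be the dimension of $\mm_p^sK_p/\mm_p^{s+1}K_p$. Then $n\sim es^m/m!$ and $N\sim es^{m-1}/(m-1)!$. Each subspace of dimension $\lfloor N/2\rfloor$ in $\mm_p^sK_p/\mm_p^{s+1}K_p$ defines a subsheaf of $K$ of colength at most $n$. We bring the colength up to $n$ using fixed quotients at other points of the support. This gives a family of distinct quotients, of dimension
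\[
\lfloor N^2/4\rfloor\sim\gamma_m(e)\,n^{2-2/m}.\qedhere
\]
\end{proof}

For Theorem \ref{thmB} we need the following case of Maruyama's boundedness theorem \cite{Mar}.

\begin{theorem}[{see \cite[Thm.~4.4]{Lan}}]\label{thm:bounded}
On a polarised normal projective variety, consider the slope semistable reflexive sheaves whose Hilbert polynomial has its two leading coefficients fixed and its third coefficient bounded below. These sheaves form a bounded family.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmB}]
Every torsion free sheaf $E$ of rank $r$ on $X$ has $e(E)=r\cdot e(\OO_X)$. Let $E$ be semistable with Hilbert polynomial $P-n$. Then $F=E^{\vee\vee}$ is slope semistable, and $\dim F/E\leq m-2$. Since $m\geq3$, the three leading coefficients of $P-n$ do not depend on $n$. By Theorem \ref{thm:bounded}, the sheaves $F$ lie in a bounded family independent of $n$. We may parametrise it by finitely many flat families, each with a fixed Hilbert polynomial $P'$. Thus $\mathrm M_X(P-n)$ is covered by the images of open subsets of finitely many relative Quot schemes, with fixed bases and with fibres $\Quot(F,P'-P+n)$. The upper bound follows from Proposition \ref{prop:upper}.

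Conversely, let $E_0$ be slope stable with Hilbert polynomial $P$. Its subsheaves of colength $n$ are slope stable. An isomorphism between two of them extends to an automorphism of $E_0^{\vee\vee}$, which is a scalar, so the two subsheaves coincide. Hence $\Quot_X(E_0,n)\to\mathrm M_X(P-n)$ is injective, and Theorem \ref{thmA} gives the lower bound.
\end{proof}

\begin{example}
Let $X$ be an integral projective variety of dimension $m\geq3$. By Theorem \ref{thmA},
\[
\lim_{n\to\infty}\frac{\dim\Hilb^nX}{\dim\Hilb^n\BP^m}=e(\OO_X)^{2/m}.
\]
So the dimensions of the Hilbert schemes of points recover the largest multiplicity of a point of $X$. In particular, the limit equals $1$ if and only if $X$ is smooth.
\end{example}

\begin{example}
Fix $d\geq1$. The Hilbert scheme of subschemes of $\BP^3$ with Hilbert polynomial $dt+1-g$ has dimension asymptotic to $(6|g|)^{4/3}/16$ as $g\to-\infty$.
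\end{example}

\section{Relation to framed sheaves}

In this section we return to the spaces $\Fr_{r,n}(\BP^m)$. For $m\geq3$, the main theorem of \cite{CR} gives an isomorphism
\[
\Fr_{r,n}(\BP^m)\cong\Quot_{\BA^m}(\OO^{\oplus r},n).
\]
The translates of the right side under $\GL_{m+1}$ form an open cover of $\Quot_{\BP^m}(\OO^{\oplus r},n)$. By Theorem \ref{thmA}, the dimension of $\Fr_{r,n}(\BP^m)$ is therefore asymptotic to $\gamma_m(r)n^{2-2/m}$.

\subsection{The 3-dimensional case}
The lower bound in Theorem \ref{thmC} uses the rank $r$ version of families studied by Iarrobino \cite{Iar84}, and more recently in \cite{GGGL} under the name of $2$-step ideals.

\begin{proof}[Proof of Theorem \ref{thmC}]
Combining \eqref{eq:quot}, Lemmas \ref{lem:delta}, \ref{lem:gin} and \ref{lem:psi}, and Propositions \ref{prop:cut} and \ref{prop:three}, we get
\[
\dim\mathrm Q_{3,r}(n)\leq\Psi_r(n)+\frac{3r-1}{2}\,n .
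\]
The function $\Psi_r$ is convex and vanishes at $0$, so it is superadditive. Moving the points of the support adds at most $3n$ dimensions. This proves the upper bound.

For the lower bound, let $L_\kappa$ be the expression maximised in the definition of $\Psi_r(n)$, and let $\kappa\geq2$ attain the maximum. Put
\[
T_0=\frac{r\kappa^2}{4},\qquad\Delta=n-r\binom{\kappa+1}{3},\qquad N=r\binom{\kappa}{2}\geq T_0 .
\]
Then $L_\kappa=T_0^2+r\kappa\Delta/2$, and
\[
L_{\kappa+1}-L_\kappa=\frac r2\Bigl(\Delta-T_0+\frac r8\Bigr),\qquad L_\kappa-L_{\kappa-1}=\frac r2\Bigl(\Delta+T_0-\frac r8\Bigr).
\]
Hence $|\Delta|\leq T_0$; for $\kappa=2$ the inequality $\Delta\geq-T_0$ just says $n\geq0$. Let $T$ be the integer in $[T_0-1,T_0+1)$ with the parity of $\Delta$. Then $|\Delta|\leq T\leq N$. Set $a=(T-\Delta)/2$ and $c=(T+\Delta)/2$.

Let $F=\bfk[x,y,z]^{\oplus r}$ and $s=\kappa-2$, so that the graded pieces $F_s$ and $F_{s+1}$ have dimensions $N$ and $N+r\kappa$. Consider the pairs of subspaces $V\subset F_s$ of dimension $a$ and $W\subset F_{s+1}$ of codimension $c$ such that $xV+yV+zV\subset W$. Such pairs exist. To see this, identify $F_s$ with $zF_s$, and list the monomials of $F_{s+1}$ by increasing degree in $x,y$. Since $a+c\leq N$, we may span $V$ by the last $a$ of the first $N$ monomials, and $W$ by all but the first $c$.

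The pairs $(V,W)$ are locally cut out by $3ac$ equations in a product of two Grassmannians. Each pair, together with a linear map $\varphi\colon V\to F_{s+1}/W$, defines a submodule
\[
\{v+\varphi(v)\mid v\in V\}+W+\mm^{s+2}F\subset F
\]
of colength $r\binom{\kappa+1}{3}-a+c=n$. Different triples $(V,W,\varphi)$ give different submodules. We obtain a family of dimension at least
\[
a(N-a)+c(N+r\kappa-c)-3ac+ac=T(2T_0-T)+\frac{r\kappa\Delta}{2}=L_\kappa-(T-T_0)^2\geq\Psi_r(n)-1 .
\]
The last assertion of the theorem follows from Lemma \ref{lem:psi}.
\end{proof}

\begin{example}
For $r=1$ and $n=78$ we have $\kappa=8$ and $(a,c)=(11,5)$. The count above gives $232$, and translations add $3$. This recovers Iarrobino's $235$-dimensional family in $\Hilb^{78}\BA^3$, see \cite[Example 4.3]{Iar84}.
\end{example}

\subsection{The 2-dimensional case}
The hypothesis $m\geq3$ cannot be dropped from Theorem \ref{thmA}. For $m=2$ the formula would predict the dimension $rn/2$ to leading order for $\Quot_{\BP^2}(\OO^{\oplus r},n)$, whereas this scheme has dimension $(r+1)n$ by Ellingsrud and Lehn \cite{EL}. On a surface the contributions that are linear in $n$, which we have treated as errors, are as large as the main term.

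\end{document}
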